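# Critical values of Asai L-functions for GL(n) over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the algebraicity of all critical values of the twisted Asai L-functions of any regular algebraic cuspidal representation of $\mathrm{GL}_n$ over a CM field. The values are expressed through Betti–Whittaker periods, Gauss sums and explicit powers of $2\pi i$. No self-duality, additional regularity or non-vanishing hypothesis is needed. The main tool extends Wang's identity between the Flicker–Rallis period and an $O(n)$-average to the whole Flicker zeta integral on the minimal $K$-type.

## 1. Introduction

### The main theorem

Let $F$ be totally real of degree $d$, and let $E/F$ be a totally imaginary quadratic extension. Let $\tilde E\subset\mathbb C$ be the Galois closure of $E$, and put $\mathfrak G=\mathrm{Aut}(\mathbb C/\tilde E)$. Fix $n\ge2$ and put $b=n(n-1)/2$ and $N=dn$.

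Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_n(\mathbb A_E)$. By [Cl] there is an integer $w$ such that $\Pi^u=\Pi\otimes|\det|_E^{-w/2}$ is unitary. At each infinite place $v$, $\Pi^u_v$ is induced from characters $(z/|z|)^{\kappa_{v,j}}$, where
$$\kappa_{v,1}>\dots>\kappa_{v,n},\qquad \kappa_{v,j}\equiv w+n-1\pmod 2 .$$
For $i<j$ put $l_{v,ij}=(\kappa_{v,i}-\kappa_{v,j})/2$. Let $\ell$ be the minimum of these positive integers and $A$ their sum.

For a finite-order Hecke character $\eta$ of $F$, let $L(s,\Pi,\eta)$ be the finite part of $L(s,\Pi^u,\mathrm{As}\otimes\eta)$. The omitted factor at $v\mid\infty$ is
$$\Gamma_{\mathbb R}(s+\epsilon_v)^n\prod_{i<j}\Gamma_{\mathbb C}(s+l_{v,ij}),\qquad \epsilon_v\in\{0,1\},\quad(-1)^{\epsilon_v}=(-1)^{w+n-1}\eta_v(-1).$$
Here $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$. An integer $m$ is therefore critical exactly in the following two cases:

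* **(R)** $1\le m\le\ell$ and $\eta_v(-1)=(-1)^{m+w+n-1}$ for all $v\mid\infty$;
* **(L)** $1-\ell\le m\le0$ and $\eta_v(-1)=(-1)^{m+w+n}$ for all $v\mid\infty$.

Call a quantity $Q(\Pi,\eta)$ *equivariant* if $\sigma(Q(\Pi,\eta))=Q({}^\sigma\Pi,{}^\sigma\eta)$ for all $\sigma\in\mathfrak G$. Let $\omega_\Pi$ be the central character restricted to $\mathbb A_F^\times$, and let $G(\cdot)$ denote the Gauss sum. Let $p(\Pi)$ be the bottom-degree Betti–Whittaker period, normalized in §4 and §6. It does not depend on $m$ or $\eta$.

**Theorem 1.** *The function $L(s,\Pi,\eta)$ is holomorphic at every critical integer $m$. The quantity*
$$\frac{L(m,\Pi,\eta)}{(2\pi i)^{dm(b+n)+A}\,G(\eta)^{b+n}\,G(\omega_\Pi)\,p(\Pi)}\qquad\text{in case (R)},$$
$$\frac{L(m,\Pi,\eta)}{(2\pi i)^{dmb+A}\,G(\eta)^{b}\,G(\omega_\Pi)^{n-1}\,p(\Pi^\vee)}\qquad\text{in case (L)}$$
*is equivariant. In particular it lies in the number field $\tilde E\,\mathbb Q(\Pi,\eta)$.*

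This is the automorphic form of Deligne's conjecture [De] for Asai L-functions, over $\tilde E$. We do not identify $p(\Pi)$ with a motivic period.

### Previous results

For $n=2$, algebraicity goes back to Ghate [Gh]; see also Loeffler–Williams [LW] and Namikawa [Na].

For general $n$, Grobner–Harris–Lapid [GHL] treated the point $s=1$ for conjugate self-dual $\Pi$, up to an archimedean constant. Grobner–Lin [GL, Theorem B] made that constant a power of $2\pi i$, equivariantly under $\mathfrak G$. They assume either sufficient regularity or auxiliary non-vanishing hypotheses. Castellano–Chen–Darshan–Raghuram [CCDR] treat ratios of consecutive critical values of twisted Asai L-functions, under hypotheses that include the existence of the Asai transfer. They also announce related work of Krishnamurthy–Raghuram.

To my knowledge, for general $\Pi$ and $n\ge3$, neither the individual critical values nor the non-vanishing of the relevant archimedean modular symbol had been treated.

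Locally, Humphries–Jo [HJ] evaluated the archimedean Flicker integral on newforms, and Chen–Cheng [CC] treated minimal $K$-types $(\kappa,0,\dots,0)$. Jo–Yadav [JY] expressed the L-factor as a finite sum of such integrals. Lin–She [LS] evaluated the integral on one particular vector of each cohomological minimal $K$-type, against one particular Schwartz function.

### Method

Wang [Wa] observed that, for even weights, the Flicker–Rallis period is a weight-independent multiple of the average of the inducing section over $O(n)$. Such an average is easy to evaluate on algebraically defined vectors.

Theorem 3 below gives an identity of this kind for every $s$, every principal series, every vector of the minimal $K$-type and every Schwartz function. On the cohomological cochain, the function being averaged is constant. This gives the archimedean modular symbol exactly (Theorem 6), and Theorem 1 follows by a cup product argument.

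**Notation.** We write $U$ for the upper unipotent subgroup, $K=\mathrm U(n)$, $\mathbb R_+=(0,\infty)$ and $e_n=(0,\dots,0,1)$. For a vector or diagonal matrix $x$, put $[x]=\prod x_i$ and $d^\times x=\prod dx_i/|x_i|$. Put $\delta_n(a)=\prod|a_i|^{n+1-2i}$. Norms of matrices are Hilbert–Schmidt norms. Compact groups at infinity have volume one, and $\mathbb C$ carries twice Lebesgue measure. On $U(\mathbb R)\backslash\mathrm{GL}_n(\mathbb R)$ we use $2^n\delta_n(a)^{-1}d^\times a\,dk$, with $a\in\mathbb R_+^n$ and $k\in O(n)$.

## 2. Whittaker functions on the minimal K-type

Let $\kappa_1\ge\dots\ge\kappa_n$ be integers, $l_{ij}=(\kappa_i-\kappa_j)/2$, and $\nu\in\mathbb C^n$. Put $\chi_j(z)=(z/|z|)^{\kappa_j}|z|^{\nu_j}$. Let $I(\chi)$ be the space of smooth functions on $\mathrm{GL}_n(\mathbb C)$ that transform on the left by $\chi\delta_n^{-1}$ under the lower Borel subgroup.

Let $V_\kappa$ be the space of regular functions on $\mathrm{GL}_n(\mathbb C)$ that transform on the left by the algebraic character $\kappa$ of that subgroup. Write $(kP)(g)=P(gk)$. Each $P\in V_\kappa$ has the form
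$$P(g)=(\det g)^{\kappa_n}\,\mathbf P(p_1(g),\dots,p_{n-1}(g)).$$
Here $p_j(g)$ is the wedge of the first $j$ rows, and $\mathbf P$ is a polynomial, homogeneous of degree $\kappa_j-\kappa_{j+1}$ in $p_j$. The sections $f_P\in I(\chi)$ with $f_P|_K=P|_K$ form the minimal $K$-type.

Put $\psi(u)=\exp(4\pi i\,\mathrm{Im}\sum u_{j,j+1})$. The Jacquet integral $W_f(g)=\int_{U(\mathbb C)}f(ug)\psi^{-1}(u)\,du$ converges for $\mathrm{Re}\,\nu_1<\dots<\mathrm{Re}\,\nu_n$, and it continues holomorphically in $\nu$ [Wal, 15.4.1]. Set
$$W_P=\prod_{i<j}\Gamma_{\mathbb C}\Big(1+l_{ij}+\frac{\nu_j-\nu_i}2\Big)\,W_{f_P}.$$

For $\lambda\in\mathbb R_+^k$ and $\rho\in\mathbb R_+^{k+1}$, let $z(\lambda,\rho)$ be the $k\times(k+1)$ bidiagonal matrix with
$$z_{ii}=\rho_i/\lambda_i,\qquad z_{i,i+1}=\lambda_i/\rho_{i+1}.$$
A *pattern* is a tuple $T=(t^1,\dots,t^n)$ with $t^j\in\mathbb R_+^j$. Put
$$z_j=z(t^j,t^{j+1}),\quad Z_j=z_jz_{j+1}\cdots z_{n-1},\quad \tau_j=[t^j]/[t^{j-1}],\quad \|T\|^2=\sum_j|z_j|^2,$$
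where $[t^0]=1$. Let $\wedge Z_j$ be the wedge of the rows of $Z_j$.

The next formula is of Givental's type. It is obtained by iterating Jacquet's Godement section [Ja]; the underlying recursion also appears in [IM] and [LS].

**Proposition 2.** *For $a=t^n\in\mathbb R_+^n$,*
$$W_P(a)=4^b\delta_n(a)\int\mathbf P(\wedge Z_1,\dots,\wedge Z_{n-1})\prod_j\tau_j^{\nu_j}\,e^{-2\pi\|T\|^2}\,d^\times t^1\cdots d^\times t^{n-1}.\tag{1}$$

*Proof.* Both $a_i/t^j_i$ and $t^j_i/a_{i+n-j}$ are products of entries of the $z$'s. Hence the right side converges and is entire in $\nu$. We may therefore assume $\mathrm{Re}\,\nu_1<\dots<\mathrm{Re}\,\nu_n$. Since $\prod\tau_j=[a]$, we may also twist so that $\chi_n=1$. We use induction on $n$, the case $n=1$ being trivial.

Now $P(g)=\tilde P(z_g)$, where $\tilde P$ is a polynomial and $z_g$ consists of the first $n-1$ rows of $g$. For an $(n-1)\times n$ matrix $z$, the function $P_z(h)=\tilde P(hz)$ lies in $V_{(\kappa_1,\dots,\kappa_{n-1})}$. Define
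$$f(g)=|\det g|^{n-1}\int_{\mathrm{GL}_{n-1}(\mathbb C)}e^{-2\pi|hz_g|^2}f_{P_{hz_g}}(h^{-1})\,|\det h|^n\,dh .$$
A change of variable shows that $f\in I(\chi)$.

We normalize $dh$ as follows. Write $h=k'B$, with $k'$ unitary and $B$ triangular with positive diagonal. Then
$$dh=dk'\prod_i4B_{ii}^{\,e_i}d^\times B_{ii}\prod dB_{ij},$$
where $e_i=2-2i$ for upper triangular $B$, and $e_i=2i-2(n-1)$ for lower triangular $B$. These are the same Haar measure, by conjugation with the long Weyl element.

Take $g=k\in K$ and $B$ lower triangular. Then $|hz_k|=|B|$ and
$$f_{P_{hz_k}}(h^{-1})=P(k)\prod_iB_{ii}^{\kappa_i-\nu_i+n-2i}.$$
Since $4\int_0^\infty e^{-2\pi r^2}r^{2s}d^\times r=\Gamma_{\mathbb C}(s)$, we get
$$f=\prod_{i<n}\Gamma_{\mathbb C}\big(1+(\kappa_i-\nu_i)/2\big)\,f_P.\tag{2}$$
With absolute values, the same computation bounds the integral defining $f$ by a spherical section. This justifies Fubini's theorem below.

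In $W_f(a)$, write the first $n-1$ rows of $u$ as $u'(1_{n-1},y)$, and replace $h$ by $hu'^{-1}$. The $u'$-integral is a Jacquet integral in rank $n-1$, so
$$W_f(a)=[a]^{n-1}\iint e^{-2\pi|z|^2}\,W_{f_{P_z}}(h^{-1})\,e^{-4\pi i\,\mathrm{Im}\,y_{n-1}}|\det h|^n\,dy\,dh,\qquad z=h(1_{n-1},y)a .$$
Write $h=k't^{-1}u''$ with $t\in\mathbb R_+^{n-1}$ and $u''$ upper unipotent. The integrand is independent of $k'$. For $k'=1$, the matrix $z$ is upper trapezoidal with $z_{ii}=a_i/t_i$. Taking its entries above the diagonal as variables gives
$$W_f(a)=4^{n-1}\delta_n(a)\iint e^{-2\pi|z|^2}\frac{W_{f_{P_z}}(t)}{\delta_{n-1}(t)}\prod_ie^{-4\pi i(t_i/a_{i+1})\mathrm{Im}\,z_{i,i+1}}\prod_{i<j}dz_{ij}\,d^\times t .$$
The vector $P_z$ is a holomorphic polynomial in $z$. For a holomorphic polynomial $Q$ and real $c$,
$$\int_{\mathbb C}Q(z)\,e^{-2\pi|z|^2-4\pi ic\,\mathrm{Im}\,z}dz=Q(c)\,e^{-2\pi c^2}.$$
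So integration over the $z_{ij}$ replaces $z$ by $z(t,a)$. Together with (2) and the induction hypothesis, this gives (1). ∎

## 3. The Flicker integral as a compact average

Put
$$Z(s,W,\Phi)=\int_{U(\mathbb R)\backslash\mathrm{GL}_n(\mathbb R)}W(h)\Phi(e_nh)|\det h|^s\,dh .$$

**Theorem 3.** *Let $P\in V_\kappa$ and $\Phi\in\mathcal S(\mathbb R^n)$. If $\mathrm{Re}(s+\nu_j)>0$ for all $j$, the integral converges absolutely and*
$$Z(s,W_P,\Phi)=\prod_{i<j}\Gamma_{\mathbb C}\Big(s+l_{ij}+\frac{\nu_i+\nu_j}2\Big)\int_{O(n)}P(k)\int_{(\mathbb R^\times)^n}\Phi(xk)\prod_j\chi_j(x_j)|x_j|^s\,d^\times x\,dk .$$

For $s=1$, $\nu=0$ and even $\kappa$, the inner integral is $\int\Phi$. This case is Wang's identity [Wa, Theorem 1.1] on the minimal $K$-type.

Wang's proof uses uniqueness of invariant functionals. For general $s$ the average is not known beforehand to be an invariant functional, so we use a change of variables instead. It is modelled on the geometric RSK and Burge correspondences, used for spherical Whittaker functions in [OSZ] and [BOZ]. The additional point here is that it orthonormalizes the flag $(Z_j)$.

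Below, *measure-preserving* refers to the measures $d^\times$. For $\lambda,\mu\in\mathbb R_+^k$, let $Y(\lambda,\mu)$ be the $k\times k$ lower bidiagonal matrix with $Y_{ii}=\lambda_i/\mu_i$ and $Y_{i+1,i}=\mu_i/\lambda_{i+1}$.

**Lemma 4.** *Fix $k\ge0$ and $\lambda,\zeta\in\mathbb R_+^k$. There is a measure-preserving bijection $\rho\mapsto(\mu,y)$ from $\mathbb R_+^{k+1}$ to $\mathbb R_+^k\times\mathbb R_+$ such that, with $\mu_0=0$,*
$$y=\frac{[\rho][\mu]}{[\lambda][\zeta]},\qquad y^2=\rho_{k+1}^2-\mu_k^2,$$
*and the following hold.*

*(a) We have $z(\lambda,\rho)z(\zeta,\rho)^t=Y(\lambda,\mu)Y(\zeta,\mu)^t$ and*
$$|z(\lambda,\rho)|^2+|z(\zeta,\rho)|^2=|Y(\lambda,\mu)|^2+|Y(\zeta,\mu)|^2 .$$

*(b) For any $\tilde\zeta=(\zeta,\zeta_{k+1})\in\mathbb R_+^{k+1}$, we have $z(\lambda,\rho)Y(\rho,\tilde\zeta)=Y(\lambda,\mu)z(\mu,\tilde\zeta)$ and*
$$|z(\lambda,\rho)|^2+|Y(\rho,\tilde\zeta)|^2=|Y(\lambda,\mu)|^2+|z(\mu,\tilde\zeta)|^2+(y/\zeta_{k+1})^2 .$$

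*Proof.* Put $c_i=\lambda_i\zeta_i$. As in Rutishauser's qd algorithm, define
$$D_1=\rho_1^2,\qquad\mu_i^{-2}=D_i/c_i^2+\rho_{i+1}^{-2},\qquad D_{i+1}=\rho_{i+1}^2-\mu_i^2,\qquad y^2=D_{k+1}.$$
If $(p,q)=(D_i/c_i^2,\rho_{i+1}^{-2})$, then $(\mu_i^{-2},D_{i+1}/\mu_i^2)=(p+q,p/q)$. The map $(p,q)\mapsto(p+q,p/q)$ is a measure-preserving bijection of $\mathbb R_+^2$, so $\rho\mapsto(\mu,y)$ is one too. We also get $D_{i+1}=D_i\rho_{i+1}^2\mu_i^2/c_i^2$, which gives the product formula for $y$.

The recursion says that
$$\rho_i^2+c_i^2/\rho_{i+1}^2=\mu_{i-1}^2+c_i^2/\mu_i^2 .$$
Dividing by $c_i$ gives equality of the diagonal entries in (a). The off-diagonal entries are $\lambda_i/\zeta_{i+1}$ and $\zeta_i/\lambda_{i+1}$ on both sides. Multiplying instead by $\lambda_i^{-2}+\zeta_i^{-2}$ and summing over $i$ gives the norm identity.

The matrices $Y(\rho,\tilde\zeta)$ and $z(\mu,\tilde\zeta)$ are $z(\zeta,\rho)^t$ and $Y(\zeta,\mu)^t$ with one column appended. These columns vanish except for their last entries, which are $\rho_{k+1}/\zeta_{k+1}$ and $\mu_k/\zeta_{k+1}$. So (b) follows from (a). ∎

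**The sweep.** Let $t^1,\dots,t^{n-1}$ and a vector $\hat t^{\,n-1}\in\mathbb R_+^{n-1}$ be given. For $j=n-2,\dots,0$, apply Lemma 4(b) to $(\lambda,\rho,\tilde\zeta)=(t^j,t^{j+1},\hat t^{\,j+1})$, and put
$$\hat t^{\,j}=\mu,\qquad r_{j+1,n}=y/\hat t^{\,j+1}_{j+1}.$$
This produces a pattern $\hat T$ of size $n-1$. For fixed $\hat t^{\,n-1}$, the map
$$(t^1,\dots,t^{n-1})\mapsto(\hat t^{\,1},\dots,\hat t^{\,n-2},r_{1n},\dots,r_{n-1,n})$$
is a measure-preserving bijection. With $Y_j=Y(t^j,\hat t^{\,j})$ and $\hat Z_{n-1}=1$, the lemma gives, for $j<n$,
$$\begin{gathered}z_j\cdots z_{n-2}Y_{n-1}=Y_j\hat Z_j,\qquad\det Y_j=\prod_{i\le j}r_{in},\qquad\tau_j=\hat\tau_jr_{jn},\\ \sum_{j\le n-2}|z_j|^2+|Y_{n-1}|^2=\|\hat T\|^2+\sum_ir_{in}^2 .\end{gathered}\tag{3}$$

*Proof of Theorem 3.* We construct a measure-preserving bijection $T\mapsto((r_{ij})_{i<j},x)$ onto $\mathbb R_+^b\times\mathbb R_+^n$, and matrices $k_T\in SO(n)$, such that, with $r_{ji}=r_{ij}$,
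$$\|T\|^2=\sum_{i<j}r_{ij}^2,\quad\tau_j=x_j\prod_{i\ne j}r_{ij},\quad\wedge Z_h=\Big(\prod_{i\le h<j}r_{ij}\Big)p_h(k_T),\quad xk_T=t^n_ne_n.\tag{4}$$
For $n=1$ take $x=t^1$.

For $n>1$, apply Lemma 4(a) with $\lambda=\zeta=t^{n-1}$ and $\rho=t^n$. Put $\hat t^{\,n-1}=\mu$ and $x_n=y$. Then perform the sweep and apply the induction hypothesis to $\hat T$. The first two identities in (4) follow from (3), together with $|z_{n-1}|=|Y_{n-1}|$ and $x_n=\tau_n/\det Y_{n-1}$.

By Lemma 4(a), the matrix $Q=Y_{n-1}^{-1}z_{n-1}$ has orthonormal rows. Add a last row to obtain $\tilde Q\in SO(n)$, and put $k_T=\mathrm{diag}(k_{\hat T},1)\tilde Q$. By (3) we have $Z_h=Y_h\hat Z_hQ$, which gives the third identity.

The last column of $Q$ is $(0,\dots,0,\mu_{n-1}/t^n_n)^t$. The entry $\tilde Q_{nn}$ equals its cofactor, which is positive. Since $x_n^2=(t^n_n)^2-\mu_{n-1}^2$, this entry is $x_n/t^n_n$. By induction the last column of $k_T$ is $x^t/t^n_n$, which is the fourth identity.

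Now insert (1), applied to $kP$, into $Z(s,W_P,\Phi)$. The factors $\delta_n$ cancel, and (4) gives
$$2^n4^b\int\prod_{i<j}r_{ij}^{\,2s+2l_{ij}+\nu_i+\nu_j}e^{-2\pi r_{ij}^2}\prod_jx_j^{s+\nu_j}\int_{O(n)}P(k_Tk)\,\Phi(xk_Tk)\,dk\,d^\times r\,d^\times x.\tag{5}$$
This converges absolutely in the stated range. Invariance of $dk$ removes $k_T$, and the $r$-integrals give the Gamma factors. Finally, $P(\varepsilon k)=\chi(\varepsilon)P(k)$ for diagonal sign matrices $\varepsilon$. This converts $2^n\int_{\mathbb R_+^n}$ into the stated integral over $(\mathbb R^\times)^n$. ∎

One case of Theorem 1 also needs a Rankin–Selberg integral of the kind computed in [IM]. The same method evaluates it in our normalization.

**Lemma 5.** *For $\nu=0$ and $P,P'\in V_\kappa$,*
$$\int_{\mathbb R_+^n}\int_KW_P(ak)\overline{W_{P'}(ak)}\,e^{-2\pi a_n^2}\frac{[a]^2}{\delta_n(a)^2}\,dk\,d^\times a=(4\pi)^{-n}\prod_{i<j}\Gamma_{\mathbb C}(1+l_{ij})^2\int_KP\overline{P'}.$$

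*Proof.* By (1), we integrate over pairs of patterns $T,T'$ with common top row $a$. Schur orthogonality gives
$$\int_KP(gk)\overline{P'(g'k)}\,dk=P_0(gg'^*)\int_KP\overline{P'},$$
where $P_0\in V_\kappa$ is the product of powers of leading principal minors. By the Cauchy–Binet formula, the $K$-integral of the two polynomial factors is therefore $\prod_{h<n}\det(Z_hZ_h'^{\,t})^{\kappa_h-\kappa_{h+1}}\int_KP\overline{P'}$.

Apply Lemma 4(a) to $(\lambda,\zeta,\rho)=(t^{n-1},t'^{\,n-1},a)$, and put $x_n=y$. Sweep both patterns with the resulting $\mu$, and iterate. By (3), this gives measure-preserving coordinates $(r,r',x)$ in which
$$\det(Z_hZ_h'^{\,t})=\prod_{i\le h<j}r_{ij}r'_{ij},\quad\|T\|^2+\|T'\|^2=|r|^2+|r'|^2,\quad[a]=[x][r][r'],\quad a_n^2=|x|^2 .$$
The integral now factors into Gamma integrals. Each $x_j$ contributes $1/(4\pi)$. ∎

## 4. The archimedean modular symbol

Return to $\Pi$. Write $H=\mathrm{GL}_n/F$ and $H_\infty=\mathrm{GL}_n(\mathbb R)^d\subset\mathrm{GL}_N(\mathbb R)$. As an algebraic character of $H_\infty$, $\det$ means the determinant on $\mathbb R^N$.

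**Whittaker functions.** Choose $\mathfrak d\in E^\times$ of trace zero over $F$. Put $\psi_E(x)=\psi_{\mathbb Q}(\mathrm{Tr}_{E/\mathbb Q}\,\mathfrak dx)$, where $\psi_{\mathbb Q}$ is $e^{2\pi ix}$ at infinity. Identify $E_v$ with $\mathbb C$ so that $\mathfrak d=-ic_v$ with $c_v>0$. Then $c_v\in i\tilde E$.

Put $\Delta(c)=\mathrm{diag}(c^{n-1},\dots,c,1)$. We embed $V_{\kappa_v}$ in the Whittaker model of $\Pi_v$ by sending $P$ to
$$c_v^{-\sum_{i<j}l_{v,ij}}\,\delta_n(\Delta(c_v))^{-1}\,W_P(\Delta(c_v)g)\,|\det g|^w\qquad(\nu=0).\tag{6}$$
In Theorem 3 and Lemma 5, apart from the shift by $w$, this replaces each $\Gamma_{\mathbb C}(s+l)$ by $c_v^{-s-l}\Gamma_{\mathbb C}(s+l)$. For an integer $m\ge1$ put
$$\mathcal G(m)=\prod_v\prod_{i<j}c_v^{-m-l_{v,ij}}\Gamma_{\mathbb C}(m+l_{v,ij})\ \in\ (2\pi i)^{-dbm-A}\tilde E^\times.\tag{7}$$

**Cochains.** Let $R_v$ be the algebraic representation of $\mathrm{GL}_n$ with highest weight $\alpha_{v,i}=(\kappa_{v,i}+w-n-1+2i)/2$. The coefficient system of $\Pi$ is $M=\bigotimes_vM_v$, where
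$$M_v(g)=R_v^\vee(g)\otimes R_v(\bar g)\,(\det\bar g)^{-w}.$$
It is defined over $\tilde E$. Let $u\in M$ be the product over $v$ of rational vectors of the form (lowest weight)$\otimes$(highest weight). Let $u^\dagger\in M^\vee$ be the dual extremal vector.

Let $\mathfrak p$ be the space of $d$-tuples of Hermitian matrices modulo $\mathbb R\cdot1$, and let $\mathfrak q\subset\mathfrak p$ be its real symmetric part. Let $\varpi_0$ be the wedge of the $db$ coordinate functionals $X\mapsto X_{v,ij}$ with $i<j$. Let $\varpi_1$ be a rational top form on the diagonal part $\mathbb R^N/\mathbb R\cdot1$. For $k\in K^d$ define
$$\varpi(\mathbf X)(k)=\varpi_0(k\mathbf Xk^{-1})\,k^{-1}u,\qquad\varpi^\dagger(\mathbf X)(k)=(\overline{\varpi_0}\wedge\varpi_1)(k\mathbf Xk^{-1})\,k^{-1}u^\dagger.\tag{8}$$

Extend the first function holomorphically in $k$, using $\bar k^{-1}=k^t$. Both of its factors are left invariant under lower unipotent matrices. Their torus weights are $(n+1-2i)_i$ and $(2\alpha_{v,i}-w)_i$, which add up to $\kappa_v$. So $\varpi(\mathbf X)$ lies in $\bigotimes_vV_{\kappa_v}\otimes M$. In the same way, the coordinates of $\varpi^\dagger(\mathbf X)$ are complex conjugates of elements of $\bigotimes_vV_{\kappa_v}$.

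Thus $\varpi$ and $\varpi^\dagger$ are nonzero $(\mathfrak g,K^d\mathbb R_+)$-cochains for $\Pi_\infty\otimes M$ and $\Pi_\infty^\vee\otimes M^\vee$. Their degrees are $db$ and $db+N-1=\dim\mathfrak q$. The differentials of these complexes vanish [BW, II.3.1]. The cohomology in these extreme degrees is one-dimensional, by [Cl, Lemme 3.14] and the Künneth formula. So the two cochains are generators.

We realize $\varpi$ in the Whittaker model by (6) and denote the result by $W_\varpi$. For $\varpi^\dagger$ we use the complex conjugate of (6), with $w$ replaced by $-w$.

**The Eisenstein kernel.** Assume (R), and put $q=N(m-1)$. Let $V=F^n\otimes\mathbb R=\mathbb R^N$ consist of row vectors, and let $V^*$ be the dual space of column vectors. Put $\mathcal X=H_\infty/SO(n)^d\mathbb R_+$. For $x\in V\setminus0$ define
$$\xi_x:\mathcal X\to V^*,\quad\xi_x(g)=\frac{gg^tx^t}{|xg|^2},\qquad\theta_x=\xi_x^*(\xi^q\,\Omega),$$
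where $\Omega=\sum_i(-1)^{i-1}\xi_i\,d\xi_1\cdots\widehat{d\xi_i}\cdots d\xi_N$. Note that $x\cdot\xi_x=1$.

The $(N-1)$-form $\theta_x$ takes values in $M'=\mathrm{Sym}^q(V^*_{\mathbb C})\otimes\det$. It is homogeneous of degree $-Nm$ in $x$, and
$$g^{-1}\cdot g^*\theta_x=\theta_{xg}\qquad(g\in H_\infty).\tag{9}$$
We write $\theta_x(\mathbf X)$ for its value at the base point on $\mathbf X\in\wedge^{N-1}\mathfrak q$.

**The coefficient pairing.** We have $\alpha_{v,i}-\alpha_{v,i+1}=l_{v,i,i+1}-1\ge m-1$. By Pieri's rule, $R_v\otimes\mathrm{Sym}^{n(m-1)}$ contains $R_v\otimes\det^{m-1}$ exactly once. Projecting $\mathrm{Sym}^q$ onto $\bigotimes_v\mathrm{Sym}^{n(m-1)}$ therefore gives a nonzero $H_\infty$-map, defined over $\tilde E$,
$$\beta:M\otimes M'\to{\det}^{m-w}.$$
A lowest weight vector tensored with a highest weight vector generates the tensor product. Hence $\beta(u,\cdot)\ne0$. By torus weights, this functional is supported on a single monomial. We normalize $\beta$ by
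$$\beta(u,\xi^q)=[\xi]^{m-1}.$$

Let $\mathbf X_1$ be the wedge of $N-1$ diagonal matrix units. Let $\mathbf X_{\rm top}\in\wedge^{\rm top}\mathfrak q$ be the wedge of $\mathbf X_1$ with all the matrices $E_{v,ij}+E_{v,ji}$, $i<j$. The archimedean modular symbol is
$$\mathcal P_\infty=\int_{\mathbb R_+U(\mathbb R)^d\backslash H_\infty}\eta(\det h)\,|\det h|^{m-w}\,\beta\big(W_\varpi(h)\wedge\theta_{e_nh}\big)(\mathbf X_{\rm top})\,dh .$$

**Theorem 6.** *In case (R) this integral converges absolutely, and*
$$\mathcal P_\infty=\pm2^N\frac{\Gamma(m)^N}{\Gamma(Nm)}\,\mathcal G(m)\ne0 .$$
*The sign depends only on the ordering of coordinates.*

*Proof.* Use (4) at every place. Scaling a pattern fixes $r$ and $k_T$ and scales $x$, so (5) applies modulo $\mathbb R_+$. Since $\det k_T=1$, we obtain
$$\mathcal P_\infty=2^N\mathcal G(m)\int_{\mathbb R_+^N/\mathbb R_+}[x]^m\int_{O(n)^d}J(k,x)\,dk\,d^\times x,$$
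where
$$J(k,x)=\eta(\det k)\,\beta\big(\varpi(\cdot)(k)\wedge\theta_{xk}\big)(\mathbf X_{\rm top}).$$

By (9), $\theta_{xk}(\mathbf X)=k^{-1}\theta_x(k\mathbf Xk^{-1})$. Also $k$ acts on $\wedge^{\rm top}\mathfrak q$ by $(\det k)^{n+1}$. Using (8) and the equivariance of $\beta$, we find
$$J(k,x)=\eta(\det k)(\det k)^{m-w+n+1}J(1,x)=J(1,x).$$
The last equality is exactly the parity condition in (R).

The form $\varpi_0$ vanishes when one of its arguments is diagonal. So $J(1,x)=\pm\beta(u,\theta_x(\mathbf X_1))$. By (9), the remaining integral is that of the form $\beta(u,\theta_{(1,\dots,1)})$ over the positive diagonal torus modulo $\mathbb R_+$. On that torus, $\xi_{(1,\dots,1)}(a)=(a_i^2/|a|^2)_i$ is a diffeomorphism onto the open standard simplex. We get Dirichlet's integral $\int[\xi]^{m-1}\Omega=\pm\Gamma(m)^N/\Gamma(Nm)$. ∎

## 5. Rationality of the Eisenstein class

For $\sigma\in\mathfrak G$, let $t_\sigma\in\hat{\mathbb Z}^\times$ be its cyclotomic character. Put $\mathcal Y_F=H(F)\backslash(\mathcal X\times H(\mathbb A_{F,f}))$, always taken at a sufficiently small level.

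Let $\phi$ be a Schwartz function on $\mathbb A_{F,f}^n$ with
$$\phi(0)=0,\qquad\textstyle\int\phi=0.\tag{10}$$
Define an $M'$-valued form on $\mathcal Y_F$ by
$$\mathcal E_\phi(s)=(2\pi i)^{-Nm}\sum_{x\in F^n\setminus0}\phi(xg_f)\Big(\frac{|\det g|_{\mathbb A}}{|xg_\infty|^N}\Big)^s\theta_x .$$
Up to a reciprocal Gamma factor and an exponential, its coordinates are Mellin transforms of theta series. By Poisson summation and (10), it is entire in $s$ and of moderate growth. Put $\mathcal E_\phi=\mathcal E_\phi(0)$.

The next result is the topological polylogarithm construction of Nori [No] and Beilinson–Kings–Levin [BKL]. We include a proof in the form we need.

**Proposition 7.** *The form $\mathcal E_\phi$ is closed. For $\sigma\in\mathfrak G$ we have $\sigma[\mathcal E_\phi]=[\mathcal E_{\phi^\sigma}]$, where $\phi^\sigma(x)=\sigma(\phi(t_\sigma^{-1}x))$.*

*Proof.* We work on one component. After translating $\phi$, we may take $g_f=1$. Let $\Lambda\subset F^n$ be a lattice whose completion contains the support of $\phi$, and put $\mathbb T=V^*/\Lambda^*$. With $e(t)=e^{2\pi it}$, write
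$$\phi(x)=\sum_{y_0\in D}a_{y_0}e(-x\cdot y_0)\qquad(x\in\Lambda),$$
where $D\subset\mathbb T$ is a finite set of torsion points. By (10) we can take $0\notin D$. Passing to $\phi^\sigma$ replaces $a_{y_0}$ by $\sigma(a_{y_0})$.

Let $\Gamma$ be the arithmetic group of the component $\Gamma\backslash\mathcal X^0$. At small level it is torsion-free, has determinant one, preserves $\Lambda$ and fixes $D$ pointwise. Put $\mathcal T=\Gamma\backslash(\mathcal X^0\times\mathbb T)$, and let $\mathcal D\subset\mathcal T$ be the union of the sections given by $D$.

*Step 1: a class is determined by its residues.* Let $\mathcal A=\prod_j\mathrm{Sym}^j(V^*_{\mathbb C})$, a power series ring. Let $\mathcal L$ be the local system on $\mathcal T$ with fibre $\mathcal A$ and connection $\nabla=d+dy$. Here $y$ is the coordinate on $\mathbb T$, and the $V^*$-valued form $dy$ acts by multiplication.

The flat sections are $e^{-y}a$ with $a\in\mathcal A$. We let $\sigma$ act on the coefficients of $a$ with respect to a basis $(\lambda_i)$ of $\Lambda^*$. Along torsion sections this agrees with the coefficientwise action on the fibre, since $e^{-y}$ is then rational.

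The cohomology of a fibre $\mathbb T$ is the Koszul cohomology of the regular sequence $(e^{\lambda_i}-1)$ in $\mathcal A$. It vanishes below degree $N$, so $H^{N-1}(\mathcal T,\mathcal L)=0$. The residue map
$$H^{N-1}(\mathcal T\setminus\mathcal D,\mathcal L)\to H^0(\mathcal D,\mathcal L)$$
is therefore injective. It commutes with $\sigma$.

*Step 2: a form with residues $a_{y_0}$.* Let $\mathrm{vol}$ be the invariant volume form of mass one on $\mathbb T$. For $x\ne0$, let $\iota$ be contraction with the vertical vector field $\xi_x$. Consider forms that are $e(x\cdot y)$ times a translation-invariant form. On these,
$$\mathsf D:=\nabla\iota+\iota\nabla=2\pi i+\xi_x+\mathsf n,$$
where $\mathsf n$ is the nilpotent derivation that sends $dy$ to $d\xi_x$ and kills functions and forms from the base. So $\mathsf D$ is invertible, and it commutes with $\nabla$.

The form $e(x\cdot y)\mathrm{vol}$ is closed. Hence $\mathrm{pol}_x=\iota\mathsf D^{-1}(e(x\cdot y)\mathrm{vol})$ satisfies $\nabla\mathrm{pol}_x=e(x\cdot y)\mathrm{vol}$. The sum $\mathrm{pol}=\sum_{x\ne0}\phi(x)\mathrm{pol}_x$ converges, in each degree of $\mathcal A$, to a $\Gamma$-invariant current. Since $\phi(0)=0$,
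$$\nabla\mathrm{pol}=\sum_{y_0\in D}a_{y_0}\delta_{y_0}.$$

Insert the factor $(|\det g|/|xg|^N)^s$ in the sum defining $\mathrm{pol}$, and expand $\phi$. Each resulting series has the form $\sum_xh_s(x)e(x\cdot(y-y_0))$, with $h_s$ smooth and homogeneous in $x$. Multiplication by $(e(\lambda\cdot(y-y_0))-1)^r$, with $\lambda\in\Lambda$, replaces $h_s$ by an $r$-th difference. This lowers its order of growth by $r$. So off $\mathcal D$ the current is smooth and holomorphic in $s$.

Thus $\mathrm{pol}$ is a closed form on $\mathcal T\setminus\mathcal D$ with residues $a_{y_0}$, up to a common sign. Its restriction to $y=0$ can be computed termwise by analytic continuation.

*Step 3: restriction to $y=0$.* Expand $\mathsf D^{-1}=\sum_j(-1)^j(2\pi i+\xi_x)^{-j-1}\mathsf n^j$. Only the term $j=N-1$ of $\mathrm{pol}_x$ contains no $dy$. At $y=0$, its part of degree $q$ is
$$\frac{(-1)^{N-1}(N-1)!}{\mathrm{covol}(\Lambda^*)}\binom{-N}{q}(2\pi i)^{-Nm}\theta_x .$$
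The covolume lies in $\tilde E^\times$. So $\mathcal E_\phi$ is a fixed $\tilde E^\times$-multiple of the degree $q$ part of $\mathrm{pol}|_{y=0}$. Step 1 finishes the proof. ∎

## 6. Proof of Theorem 1

### 6.1. Standard inputs

**Periods.** Let $\mathcal Y_E=\mathrm{GL}_n(E)\backslash\mathrm{GL}_n(\mathbb A_E)/K^d\mathbb R_+$, at small level. The map $\mathcal Y_F\to\mathcal Y_E$ is proper.

For $\sigma\in\mathfrak G$, the representation ${}^\sigma\Pi$ is cuspidal with the same archimedean component as $\Pi$. The $\Pi_f$-isotypic part of $H_c^*(\mathcal Y_E,M)$ is the cuspidal cohomology of $\Pi$ [Cl, Fr, JS]. Its cup products with classes of closed forms of moderate growth are computed by integration [Bo].

A finite Whittaker function $W$ of $\Pi$, together with $W_\varpi$, gives a cuspidal form $\varpi_W$. Put ${}^\sigma W(g)=\sigma(W(\Delta(t_\sigma)^{-1}g))$. The Betti–Whittaker periods [RS] are nonzero numbers, chosen for all conjugates of $\Pi$, such that
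$$\sigma\big([\varpi_W]/p(\Pi)\big)=[\varpi_{{}^\sigma W}]/p({}^\sigma\Pi).$$
Define $p^\dagger(\Pi)$ in the same way, using $\varpi^\dagger$ and the $\psi_E^{-1}$-Whittaker model of $\Pi^\vee$. Gauss sums satisfy $\sigma(G(\chi))={}^\sigma\chi(t_\sigma)G({}^\sigma\chi)$.

**Measures.** We use rational Haar measures at finite places and Iwasawa measures at infinite places. The latter agree, up to $\mathbb Q^\times$, with the volume forms given by the standard real bases of $\mathfrak p$ and $\mathfrak q$.

For $k\in\{F,E\}$, let $d_k$ be the discriminant. The volume of $U(k)\backslash U(\mathbb A_k)$ lies in $|d_k|^{b/2}\mathbb Q^\times$. We have $|d_F|^{1/2}\in\tilde E$ and $|d_E|^{1/2}\in i^d\tilde E$.

The quadratic character $\varepsilon_{E/F}$ restricts on $\mathbb A_{\mathbb Q}^\times$ to the character of $\mathbb Q(\sqrt{d_E})\subset\tilde E$. Hence $\varepsilon_{E/F}(t_\sigma)=1$ for $\sigma\in\mathfrak G$.

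**Local integrals.** At a finite place put
$$Z_v(s)=\int_{U(F_v)\backslash H(F_v)}W_v(h)\phi_v(e_nh)\eta_v(\det h)|\det h|^{s-w}dh .$$
We use the following facts [F1, BP].

* The global integral of a cusp form against a mirabolic Eisenstein series unfolds to the product of the local integrals.
* For unramified data, $Z_v$ is the local L-factor.
* In general, $Z_v$ is rational in $q_v^{-s}$ and converges for $\mathrm{Re}\,s\ge1$. The local L-factor has no pole in that region.
* We can make $Z_v$ a nonzero constant, with $\phi_v$ the characteristic function of a small neighbourhood of $e_n$.

Let $S$ be a large finite set of finite places, with unramified data outside $S$, and put $Z_S=\prod_{v\in S}Z_v$. Each Laurent coefficient of $Z_v$ is a finite sum. Applying $\sigma$ and substituting $h\mapsto\Delta(t_\sigma)^{-1}h$ produces the factor ${}^\sigma\eta(t_\sigma)^{-b}$. Hence
$$G(\eta)^bZ_S(m)\ \text{is equivariant},\tag{11}$$
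where $\sigma$ transports $(W,\phi)$ to $({}^\sigma W,\sigma\circ\phi)$. The same statements hold for the Rankin–Selberg integrals of $\Pi\times\Pi^\vee$ [JS], with no Gauss sum.

The local Langlands correspondence, twisted by $|\det|^{(1-n)/2}$, commutes with $\mathrm{Aut}(\mathbb C)$ [He]. So the local L-values at $m\ge1$ are equivariant and nonzero. In case (R) it therefore suffices to treat the partial L-function $L^S$.

### 6.2. Case (R): the main case

Suppose that at some finite place $v_0$ there are data with $\int\phi_{v_0}=0$ and $Z_{v_0}(m)\ne0$. Take $S$ to contain $v_0$ and at least one other place. At the other places of $S$, take $\phi_v$ supported near $e_n$ with $Z_v(m)\neq0$. Then (10) holds and $Z_S(m)\ne0$.

The function
$$\varrho(g)=\eta(\det g)\,|\det g|_{\mathbb A}^{m-w}\,(\det g_\infty)^{w-m}$$
is locally constant with values in $\mathbb Q(\eta)$. It defines an equivariant class in $H^0(\mathcal Y_F,\det^{w-m})$. Consider the cup product
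$$I=\int_{\mathcal Y_F}\varrho\;\beta(\varpi_W\wedge\mathcal E_\phi).$$

Replace $\mathcal E_\phi$ by $\mathcal E_\phi(s)$, unfold for large $\mathrm{Re}\,s$ using (9), and continue to $s=0$. By (5), the archimedean integral converges near $s=0$, and its value there is $\mathcal P_\infty\ne0$. It follows that $L^S$ is holomorphic at $m$ and that
$$I=C\,(2\pi i)^{-Nm}\,\mathcal P_\infty\,Z_S(m)\,L^S(m,\Pi,\eta).\tag{12}$$
The constant $C\in\tilde E^\times$ depends only on the level and the measures.

Replacing $\phi$ by $\phi(t^{-1}\cdot)$, for $t\in\hat{\mathbb Z}^\times$, multiplies $Z_S$ by $(\omega_\Pi\eta^n)(t)$. Proposition 7 and the definition of $p(\Pi)$ therefore show that
$$\frac{I}{p(\Pi)\,G(\omega_\Pi)\,G(\eta)^n}$$
is equivariant. Combining this with (7), (11), (12) and Theorem 6 proves Theorem 1 in this case.

### 6.3. Case (R): the remaining case

Suppose that no such $v_0$ exists. This condition is preserved by $\mathfrak G$. We compare two residues, as in [GHL], and use §3 to find the archimedean constants.

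At every finite place we now have $Z_v(m)=\lambda_v(W_v)\int\phi_v$ for a nonzero functional $\lambda_v$. On $\Pi_v^u$, this functional transforms under $H(F_v)$ by $\eta_v^{-1}(\det)|\det|^{1-m}$. The central character is unitary, so $m=1$, and $\omega_\Pi\eta^n$ is trivial on $\hat{\mathbb Z}^\times$.

A distinguished representation is conjugate self-dual [F2]. So $(\Pi^u)^\vee\simeq(\Pi^u)^c\otimes(\eta\circ N_{E/F})$ at all finite places. With $\eta'=\eta^{-1}\varepsilon_{E/F}$, this gives
$$L^S(s,\Pi\times\Pi^\vee)=L^S(s,\Pi,\eta)\,L^S(s,\Pi^\vee,\eta').\tag{13}$$

We use the following consequence of Poisson summation. Let $k\in\{F,E\}$, and let $f$ be rapidly decreasing on $\mathrm{GL}_n(k)\mathbb R_+\backslash\mathrm{GL}_n(\mathbb A_k)$. Then
$$\int_{\mathrm{GL}_n(k)\backslash\mathrm{GL}_n(\mathbb A_k)}f(g)\sum_{x\ne0}\Phi(xg)\,|\det g|^s\,dg$$
has at most a simple pole at $s=1$. Its residue is a fixed nonzero rational multiple of
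$$|d_k|^{-n/2}\int\Phi\cdot\int f.\tag{14}$$
Here $\int\Phi$ uses Lebesgue measure at infinity and a rational measure at the finite places.

*The first factor in (13) is holomorphic at $1$.* By (R), all the characters $\chi_j\eta_v$ are odd on $\mathbb R^\times$. Theorem 3 then shows that the archimedean integral vanishes when $\Phi_\infty$ is a Gaussian. By Theorem 6, it does not vanish at $s=1$ for all data. Subtracting a multiple of a Gaussian gives data with $\int\Phi_\infty=0$ and a nonzero archimedean integral at $1$. The global integral is then holomorphic at $1$ by (14), and the claim follows.

The left side of (13) has a simple pole at $1$ [JS]. The last factor has at most a simple pole, by (14). So both have nonzero residues, say $r_1$ and $r_2$, and
$$L^S(1,\Pi,\eta)=r_1/r_2 .$$

*The residue $r_1$.* Let $I_1=\int_{\mathcal Y_E}\langle\varpi_W\wedge\varpi^\dagger_{W'}\rangle$. Apply (14) over $E$, with $\Phi_\infty=e^{-2\pi|x|^2}$, and unfold.

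By (8), the function $\langle\varpi\wedge\varpi^\dagger\rangle(k)$ is constant on $K^d$. On the standard real basis of $\mathfrak p$, its value is that of $\varpi_0\wedge\overline{\varpi_0}\wedge\varpi_1$, which lies in $i^{db}\mathbb Q^\times$. By Lemma 5, the archimedean integral lies in $i^{db}\pi^{-N}\mathcal G(1)^2\mathbb Q^\times$. The discriminants contribute $|d_E|^{(b+n)/2}\in i^{db+N}\tilde E^\times$. For suitable finite data we get
$$I_1=C_1\,(2\pi i)^{-N}\mathcal G(1)^2\,r_1,$$
with $C_1$ nonzero and equivariant.

*The residue $r_2$.* Let $\beta':M^\vee\to\det^w$ be the contraction map, normalized by $\beta'(u^\dagger)=1$. Put
$$\varrho'(g)=\eta'(\det g)|\det g|_{\mathbb A}^w(\det g_\infty)^{-w},\qquad I_2=\int_{\mathcal Y_F}\varrho'\,\beta'(\varpi^\dagger_{W'}).$$
We have $\eta'_v(-1)=(-1)^{w+n+1}$. By (8), the function $\eta'(\det k)\beta'(\varpi^\dagger(\mathbf X_{\rm top})(k))$ is therefore a nonzero rational constant on $O(n)^d$.

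Theorem 3, now in the case of Wang's identity, shows that the archimedean integral is a nonzero rational multiple of $\mathcal G(1)\int\Phi_\infty$. By (11) and (14), for suitable finite data,
$$I_2=C_2\,\mathcal G(1)\,G(\eta')^{-b}\,r_2,$$
with $C_2$ nonzero and equivariant.

Both $I_1/(p(\Pi)p^\dagger(\Pi))$ and $I_2/p^\dagger(\Pi)$ are equivariant, because they are cohomological pairings. Dividing, we find that
$$(2\pi i)^{-N}\mathcal G(1)\,G(\eta')^b\,L^S(1,\Pi,\eta)/p(\Pi)$$
is equivariant. The nonzero numbers $G(\eta')G(\eta)$ and $G(\omega_\Pi)G(\eta)^n$ are also equivariant, since $\varepsilon_{E/F}(t_\sigma)=(\omega_\Pi\eta^n)(t_\sigma)=1$. Together with (7), this completes case (R).

### 6.4. Case (L)

The triple $(1-m,\Pi^\vee,\eta^{-1})$ satisfies (R). The functional equation with Artin local factors [F1, BP] gives
$$L(m,\Pi,\eta)=\varepsilon_f(m)\,\gamma_\infty(m)\,L(1-m,\Pi^\vee,\eta^{-1}).$$

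At a real place, each of the $n$ characters in the Asai parameter contributes
$$i^{\epsilon_v}\frac{\Gamma_{\mathbb R}(1-m+\epsilon_v)}{\Gamma_{\mathbb R}(m+\epsilon_v)}\in(2\pi i)^{m-1}\mathbb Q^\times,$$
because $m+\epsilon_v$ is odd. Each of the $b$ two-dimensional summands contributes
$$i^{2l+1}\frac{\Gamma_{\mathbb C}(1-m+l)}{\Gamma_{\mathbb C}(m+l)}\in(2\pi i)^{2m-1}\mathbb Q^\times .$$

Up to an integral power of the norm, the twisted Asai parameter has determinant $\omega_\Pi^n\eta^{n^2}\varepsilon_{E/F}^b$. Local constants commute with $\sigma$ when $\sigma$ also acts on the additive character. Rescaling that character by the unit $t_\sigma$ multiplies them by the determinant at $t_\sigma$ [De, §5]. Together with [He], this shows that $\varepsilon_f(m)/(G(\omega_\Pi)^nG(\eta)^{n^2})$ is equivariant.

Now apply case (R) to $L(1-m,\Pi^\vee,\eta^{-1})$. The exponent of $2\pi i$ is
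$$dn(m-1)+db(2m-1)+d(1-m)(b+n)+A=dmb+A .$$
The exponent of $G(\eta)$ is $n^2-(b+n)=b$, and that of $G(\omega_\Pi)$ is $n-1$. This proves Theorem 1. ∎
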